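\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\Pro}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Di}{\mathbb D}
\newcommand{\e}{\mathrm e}
\newcommand{\Nm}{\mathrm N}
\newcommand{\bA}{\mathbf A}
\newcommand{\bY}{\mathbf Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
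\newcommand{\cT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\eps}{\varepsilon}

\title{Galois groups in Hilbert's irreducibility theorem\\ for random polynomials of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A_1,\dots,A_k$ be independent random monic polynomials of degree $n$ whose coefficients follow a fixed non-degenerate finitely supported measure on $\Z$, for instance the uniform measure on $\{0,1\}$. We prove that for every absolutely irreducible $F\in\Z[X,Y_1,\dots,Y_k]\setminus\Z[X]$, the polynomial $F(X,A_1,\dots,A_k)$ is, up to a power of $X$, irreducible with full symmetric Galois group with probability tending to $1$ as $n\to\infty$. More generally, a geometrically integral Galois cover of the hypersurface $F=0$ with group $\Gamma$ specialises to the wreath product $\Gamma\wr\Sym_N$, up to an abelian defect which does occur. The results are unconditional.
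\end{abstract}

\section{Introduction}
\subsection{Main results}

Fix two finitely supported probability measures $\mu$ and $\mu_0$ on $\Z$, where $\mu$ is not a point mass. By a random polynomial of degree $n$ we mean
$$A(X)=X^n+\sum_{j=0}^{n-1}a_jX^j,$$
with independent coefficients, $a_0\sim\mu_0$ and $a_j\sim\mu$ for $1\le j<n$.

Odlyzko and Poonen \cite{OP} conjectured that $A$ is irreducible with probability tending to $1$ when $\mu$ is uniform on $\{0,1\}$ and $a_0=1$. After work of Konyagin \cite{Kon}, Breuillard and Varj\'u \cite{BV} treated general measures under the Riemann hypothesis for Dedekind zeta functions, and showed that the Galois group contains the alternating group. Unconditional results were obtained by Bary-Soroker and Kozma \cite{BK}, and then by Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK} for segments of at least $35$ integers. Bazin found the rate of convergence. Write $U_C$ for the set formed by $0$ and the roots of unity of degree less than $C$.

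\begin{theorem}[Bazin \cite{Baz}]\label{bazin}
If $\mu=\mu_0$ is uniform on a segment which is long enough in terms of $C$, then
$$\Pro(A\text{ reducible})=\Pro\big(\exists\omega\in U_C: A(\omega)=0\big)+O_C(n^{-C/2}).$$
\end{theorem}

More recently, the original conjecture was settled, and the alternating group was ruled out for measures of large entropy.

\begin{theorem}[Kogler \cite{Kog}]
If $\mu$ is uniform on $\{0,1\}$ and $a_0=1$, then $\Pro(A\text{ reducible})=\sqrt{2/\pi n}+O(1/n)$.
\end{theorem}

\begin{theorem}[Blachar, Breuillard and Kozma \cite{BBK}]
If $\mu$ is uniform on a segment of more than $\e^{12}$ integers, then, conditionally on $a_0\ne0$, the Galois group of $A$ is $\Sym_n$ with probability $1-O(1/\log n)$.
\end{theorem}

For polynomials of fixed degree with large coefficients, such statements are the simplest case of Hilbert's irreducibility theorem, which determines the typical Galois group in every algebraic family. We prove a theorem of this generality for bounded coefficients and large degree. From now on, $\bA=(A_1,\dots,A_k)$ consists of independent copies of $A$, and $\bY=(Y_1,\dots,Y_k)$.

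\begin{theorem}\label{main}
Let $F\in\Z[X,\bY]\setminus\Z[X]$ be absolutely irreducible, and let $f=F(X,\bA(X))$. With probability tending to $1$ as $n\to\infty$, we have $f=X^ef_1$, where $f_1$ is irreducible over $\Q$ and has the full symmetric group as its Galois group.

Moreover, for every $C>0$, and even if $F$ is only irreducible over $\Q$,
\begin{equation}\label{rate}
\Pro(f\text{ reducible over }\Q)=\Pro\big(\exists\omega\in U_C: f(\omega)=0\big)+O(n^{-C/2}).
\end{equation}
\end{theorem}

The case $F=Y_1$ removes the conditions on $\mu$ from the qualitative conclusions above. The theorem also applies to $A_1^2-X^3-1$, to the discriminant $4A_1^3+27A_2^2$ of a random elliptic surface, and to the determinant of a matrix of fixed size with random polynomial entries.

For general $F$, Bodin, D\`ebes and Najib \cite{BDN} showed that some polynomial substitutions preserve irreducibility, with no restriction on their coefficients. The arithmetic Bertini theorem of Charles \cite{Ch} gives irreducibility with probability tending to $1$ on any arithmetic variety, in a regime which corresponds here to coefficients of exponential size.

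\subsection{A master theorem}\label{master-section}

Let $V$ be an integral affine variety of dimension $k\ge1$ over $\Q$. Let $x,y_1,\dots,y_k$ be regular functions on $V$ such that $x$ is transcendental over $\Q$ and $\Q(V)$ is a finite extension of $\Q(x,y_1,\dots,y_k)$. Thus $V$ is a generically finite cover of a hypersurface $F=0$, with $F\in\Z[X,\bY]\setminus\Z[X]$ irreducible. We keep the notation $f=F(X,\bA(X))$. Call a number \emph{special} if it is $0$ or a root of unity, and put
$$Z=\big\{z\in V(\Qb):\ y_i(z)=A_i(x(z))\text{ for all }i,\ x(z)\text{ is not special}\big\}.$$

If a finite group $\Gamma$ acts freely on a set with $N$ orbits, the permutations commuting with $\Gamma$ form the wreath product $\Gamma\wr\Sym_N$. It has the normal subgroup
$$(\Gamma\wr\Sym_N)^0=\big\{(\gamma_1,\dots,\gamma_N;\pi):\ \gamma_1\cdots\gamma_N\in[\Gamma,\Gamma]\big\}.$$

\begin{theorem}\label{master}
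Assume that $V$ is geometrically integral and that $\Q(V)/\Q(x,y_1,\dots,y_k)$ is Galois with group $\Gamma$. With probability tending to $1$, the group $\Gamma$ acts freely on $Z$, its orbits are the fibres of $x$ above the $N\ge n/2$ non-zero roots of $f$, and the image of $\Gal(\Qb/\Q)$ in $\Gamma\wr\Sym_N$ contains $(\Gamma\wr\Sym_N)^0$.
\end{theorem}

\begin{remark}
When $\Gamma$ is perfect we get the whole wreath product. In general the subgroup cannot be enlarged. Take for $V$ the affine line with coordinate $T$, with $x=T^2$ and $y_1=0$. If $a_0=1$ and $n$ is even, the product of the roots of $A$ is $1$, so the Galois group of $A(T^2)$ lies in $(\Z/2\Z\wr\Sym_n)^0$.
\end{remark}

We give no rate in Theorem \ref{master}. For transitivity we have a strong one, and its uniformity in the base field will be needed.

\begin{theorem}\label{transitive}
Let $C,r\ge1$. Let $K$ be a number field of degree at most $r$ over which $V$ remains integral. With probability $1-O(n^{-C})$, the set $Z$ is a single orbit of $\Gal(\Qb/K)$, and the subscheme of $V$ defined by the equations $y_i=A_i(x)$ is reduced at the points of $Z$. The implied constant depends on $K$ only through $r$.
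\end{theorem}

For $F=Y_1$, $K=\Q$ and the Odlyzko--Poonen model, Kogler \cite{Kog} has a better, almost exponential, bound.

\subsection{Definitions and notations}

Implied constants may depend on $\mu,\mu_0,V,x,y_i,C,r$, and $n$ is always large in terms of these. An event is \emph{overwhelming} if it fails with probability $O_C(n^{-C})$ for every $C$. An algebraic number is \emph{large} if its degree exceeds $n^{1/3}$. We put
$$b_0=\exp\big((\log n)^{9/10}\big).$$

We write $M$ for the Mahler measure, $h$ for the absolute logarithmic Weil height, $\Nm$ for the norm, and $\|P\|_1$ for the sum of the absolute values of the coefficients of $P$. Recall that $M(P)\le\|P\|_1\le2^{\deg P}M(P)$, and that $h(P(\alpha))\le\log\|P\|_1+(\deg P)h(\alpha)$ for non-zero $P\in\Z[X]$. Note that $\deg f=O(n)$ and $\|f\|_1=n^{O(1)}$.

The root discriminant $\rd K=|\disc K|^{1/[K:\Q]}$ does not increase on passing to a subfield. We use three known facts about it.
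\begin{itemize}
\item If $[K(t):K]=e$, then by Silverman's inequality \cite[Theorem 2]{Si},
\begin{equation}\label{silverman}
\log\rd K(t)\le\log\rd K+\log e+(2e-2)h(t).
\end{equation}
\item There are $O_r(H^{(r+2)/4})$ fields of degree $r$ with $|\disc K|\le H$ (Schmidt \cite{Sch}).
\item For an absolute constant $c_1$ and all $r\ge c_1$, there are at most $(r^rH)^{c_1\log^3r}$ such fields up to isomorphism (Couveignes \cite{Co}).
\end{itemize}
We also use the Lang--Weil estimate \cite{LW}: an absolutely irreducible hypersurface of bounded degree in $(k+1)$-space over $\F_q$ has $q^k+O(q^{k-1/2})$ points. For a plane curve of any degree $\delta$, the error is $O(\delta^2\sqrt q)$ with an absolute constant \cite{AP}.

\subsection{Outline of the proof of Theorem \ref{master}}

The method of \cite{BKK,Baz} needs $f$ to be well distributed modulo polynomials of degree $\frac12\deg f$. When $F$ has large degree, $\bA$ does not have enough entropy for this. The argument of \cite{Kog} uses that the polynomial under study has coefficients in $\{0,1\}$. We prove Theorem \ref{transitive} instead by comparing many values of $A_1$ with one another.

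Once $A_2,\dots,A_k$ are fixed, $Z$ is cut out by the function $y_1-A_1(x)$ on a curve. We vary $A_1$ by adding $RQ$, where $R$ is fixed with large Mahler measure and $Q$ has boundedly many terms. On the associated arithmetic surface, the resulting divisors meet heavily at a few closed points above $R=0$, and little elsewhere. If many of them were reducible, we could select components which meet each other far more than they meet the remaining components. The arithmetic Hodge index theorem suggests that this is impossible. Since the genus may grow with $n$, we prove the required inequality directly, with a Cauchy determinant on the curve.

To obtain primitivity, we must exclude subfields of $\Q[X]/(f_1)$. Those of bounded degree have discriminant $n^{O(1)}$, so Theorem \ref{transitive} and a union bound dispose of them. The intermediate degrees are treated by a deterministic count.

\begin{prop}\label{count}
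For every $\kappa\ge1$ there is an $r_0$ with the following property. The number of primitive irreducible $P\in\Z[X]$ with $\deg P\le\kappa n$ and $M(P)\le n^\kappa$, such that $\Q[X]/(P)$ has a subfield of degree between $r_0$ and $(\deg P)/b_0$, is $\e^{o(n)}$.
\end{prop}

Finally, one small prime provides both a transposition and a Frobenius element which excludes subfields of index at most $b_0$.

\begin{prop}\label{local}
Let $F$ be absolutely irreducible with $\partial F/\partial Y_1\ne0$, and let $B\in\Z[X,\bY]$ be a multiple of $\partial F/\partial Y_1$ which is coprime to $F$ in $\Q[X,\bY]$. With probability tending to $1$, we have $f=X^ef_1$ with $f_1(0)\neq0$ and $\deg f_1\ge n/2$, and there is a prime $p$ such that:
\begin{enumerate}
\item[(i)] $p$ divides neither the leading nor the constant coefficient of $f_1$, and $B(\alpha,\bA(\alpha))\ne0$ for every root $\alpha\in\Fb_p$ of $f_1$;
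\item[(ii)] over $\Z_p$, $f_1$ is the product of a translate of a quadratic Eisenstein polynomial and a polynomial with separable reduction;
\item[(iii)] for some prime $\ell>b_0$, exactly one irreducible factor of $f_1\bmod p$ has degree in $\{\ell,2\ell,\dots,\lfloor b_0\rfloor\ell\}$, and its degree is $\ell$.
\end{enumerate}
\end{prop}

Theorem \ref{transitive} and the two propositions are proved in Sections \ref{orbits}, \ref{subfields} and \ref{primes}. They are combined in Section \ref{final}.

\section{Preliminary results}
\subsection{Anti-concentration and equidistribution}

Fix two atoms $u$ and $u+\Delta$ of $\mu$, with $\Delta\ge1$, each of mass at least $c>0$. We sample $a_j$, for $1\le j<n$, in two steps. With probability $2c$ the index $j$ is \emph{free}, and a fair coin chooses $a_j$ in $\{u,u+\Delta\}$. Otherwise $a_j$ follows what remains of $\mu$. For $J\subset[1,n-1]$, a \emph{$J$-difference} is a polynomial $\Delta E$, where $E\ne0$ has coefficients in $\{0,\pm1\}$ and is supported on $J$.

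\begin{lemma}\label{coins}
If no two elements of $\mathcal P\subset\Z[X]$ differ by a $J$-difference, then $\Pro(A\in\mathcal P)\le\e^{-c|J|}$. This also holds conditionally on the $a_j$ with $j\notin J$.
\end{lemma}
\begin{proof}
Given everything except the coins at the free indices of $J$, at most one outcome lies in $\mathcal P$. Averaging over the set of free indices gives the bound $(1-c)^{|J|}$.
\end{proof}

In particular, let $\alpha\ne0$ belong to $\Qb$, or to $\Fb_p$ with $p\nmid\Delta$. For every integer $\ell\le\min(\deg\alpha,n-1)$,
\begin{equation}\label{degree-bound}
\sup_\beta\Pro(A(\alpha)=\beta)\le\e^{-c\ell}.
\end{equation}
For small degrees we use the argument of \cite{Kon,BV}.

\begin{lemma}\label{dobro}
If $\alpha\in\Qb$ is not special and has degree at most $n^2$, then $\sup_\beta\Pro(A(\alpha)=\beta)\le\exp(-n^{9/10})$.
\end{lemma}
\begin{proof}
Call a prime $q$ bad if $\Q(\alpha^q)\ne\Q(\alpha)$. If $q$ is bad and $q\nmid m$, then $\Q(\alpha^{mq})\ne\Q(\alpha^m)$, since otherwise $\alpha\in\Q(\alpha^m,\alpha^q)=\Q(\alpha^q)$. Hence there are at most $\log_2n^2$ bad primes, and some prime $q\in[\log^5n,2\log^5n]$ is not bad. Dobrowolski's theorem \cite{Do} gives $\log M(\alpha)\gg(\log n)^{-3}$, so $M(\alpha^q)=M(\alpha)^q>n$. Thus no $J$-difference vanishes at $\alpha$ when $J$ consists of the multiples of $q$, and Lemma \ref{coins} applies.
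\end{proof}

We will combine these bounds with the Schwartz--Zippel inequality: a non-zero polynomial of degree $\delta$, evaluated at independent variables whose atoms have mass at most $\eta$, vanishes with probability at most $\delta\eta$.

\begin{lemma}\label{equi}
Fix $m\ge2$ coprime to $\Delta$. Let $H\in\Z[X]$ be monic, with $1\le\deg H\le2n^{1/4}$ and $H(0)$ coprime to $m$. For large $n$, the law of $A$ in $\Z[X]/(m,H)$ is within $\exp(-n^{2/3})$ of the uniform law in total variation.
\end{lemma}
\begin{proof}
Put $\delta=\deg H$. Any $\delta$ consecutive elements $\Delta X^j$ form a basis of the quotient over $\Z/m\Z$. A non-trivial additive character $\chi$ is non-trivial on one of them, and for that index $|\E\chi(a_jX^j)|\le\vartheta:=1-2c+2c\cos(\pi/m)<1$. So the distance is at most $m^\delta\vartheta^{\lfloor(n-1)/\delta\rfloor}$.
\end{proof}

\subsection{Roots of small degree and small subvarieties}

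\begin{lemma}\label{small}
With overwhelming probability, $f\ne0$, and a root of $f$ is large if and only if it is not special. Moreover, $f$ vanishes at a root of unity of degree at least $C$ with probability $O(n^{-C/2})$.
\end{lemma}
\begin{proof}
Since $F$ is irreducible and $F\notin\Z[X]$, the polynomial $F(\alpha,\bY)$ is non-zero for every $\alpha$. Therefore
\begin{equation}\label{SZ}
\Pro(f(\alpha)=0)\ll\sup_\beta\Pro(A(\alpha)=\beta).
\end{equation}
Taking $\alpha=2$ shows that $f\neq0$ is overwhelming. There are $\exp(O(n^{2/3}))$ algebraic numbers of degree at most $n^{1/3}$ and Mahler measure $n^{O(1)}$, and Lemma \ref{dobro} excludes the non-special ones. There are $n^{O(1)}$ roots of unity of degree $O(n)$, and \eqref{degree-bound} excludes those of degree greater than $\log^2n$.

Let now $\alpha$ have order $m$, with $C\le\varphi(m)\le\log^2n$. As in \cite[\S3.1]{Baz}, the sums $a'_i=\sum_{j\equiv i\ (m)}a_j$ are independent, and by the Kolmogorov--Rogozin inequality their atoms have mass $O(\sqrt{m/n})$. Given the $a'_i$ with $\varphi(m)\le i<m$, the value $A(\alpha)$ determines the others. So \eqref{SZ} is $\ll(O(m/n))^{\varphi(m)/2}$, and the sum over $m$ is $O(n^{-C/2})$.
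\end{proof}

The next lemma is a form of Ekedahl's sieve \cite{Ek}.

\begin{lemma}\label{avoid}
Let $\Omega$ be $\Qb$ or $\Fb_p$. Let $\mathcal A\subset\Omega$ be an infinite set such that $\sup_\beta\Pro(A(\alpha)=\beta)\le\eta$ for all $\alpha\in\mathcal A$. If $W\subset\Omega^{k+1}$ is Zariski closed of dimension at most $k-1$, then
$$\Pro\big(\exists\alpha\in\mathcal A:(\alpha,\bA(\alpha))\in W\big)=O_W(n\eta).$$
\end{lemma}
\begin{proof}
We use induction on $k$. When $k=0$, $W$ is empty. Otherwise, the set $W'$ of $w\in\Omega^k$ with $\{w\}\times\Omega\subset W$ is closed of dimension at most $k-2$, and the induction hypothesis applies to it. The projection of $W$ to $\Omega^k$ lies in a hypersurface $H=0$. Evaluating at some $\alpha\in\mathcal A$ with $H(\alpha,\cdot)\ne0$, we see that $H(X,A_1,\dots,A_{k-1})\ne0$ outside an event of probability $O(\eta)$. This polynomial then has $O(n)$ roots, which do not depend on $A_k$. For each root $\alpha$ which does not give a point of $W'$, only $O(1)$ values of $A_k(\alpha)$ give a point of $W$.
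\end{proof}

\section{Ruling out two large orbits}\label{orbits}

In this section we prove Theorem \ref{transitive}.

\subsection{Reduction to a curve}\label{curve}

After renumbering, $x,y_2,\dots,y_k$ is a transcendence basis of $\Q(V)$. Write $\bY'=(Y_2,\dots,Y_k)$. Choose a primitive element $t$ of $\Q(V)$ which is integral over $\Z[x,y_2,\dots,y_k]$, and let $G_0\in\Z[X,\bY',T]$ be its minimal polynomial, monic of degree $d$ in $T$. Write $y_1=U_0/D_0$ with $U_0\in\Z[X,\bY',T]$ and $0\neq D_0\in\Z[X,\bY']$. Multiplying $U_0$ and $D_0$ by a common factor, we may assume that $\disc_TG_0$ divides $D_0$, and that $(x,y_2,\dots,y_k,t)$ identifies the open subset $V^0=\{D_0\neq0\}$ of $V$ with $\{G_0=0,\ D_0\ne0\}$. In particular $G_0$ is irreducible over $K$.

Let $G(X,T)$, $U(X,T)$ and $D(X)$ be obtained by substituting $A_i(X)$ for $Y_i$, $i\ge2$. For a possible value $P$ of $A_1$, put
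$$\cC=\{(x,t)\in\Qb^2:G(x,t)=0,\ D(x)\ne0\},\qquad g_P=U-DP,\qquad f_P=\Res_T(G,g_P).$$
The curve $\cC$ is smooth and unramified over the $x$-line. The equations $y_i=A_i(x)$ define on $V^0$ the zero scheme of $g_{A_1}$ on $\cC$. We call a point of $\cC$ large if its $x$-coordinate is large. All these polynomials have degree $O(n)$ and norm $\|\cdot\|_1=n^{O(1)}$. Fix $\kappa\geq1$ such that $\deg f_P\le\kappa n$ always holds.

\begin{lemma}\label{G-irred}
With overwhelming probability, $G$ is irreducible over every number field over which $G_0$ is irreducible.
\end{lemma}
\begin{proof}
We count components by counting points, in the spirit of \cite{BV}. Let $e$ be the number of absolutely irreducible factors of $G_0$. Fix a large prime $p$, so that $p\nmid\Delta$, $\disc_TG_0\not\equiv0$, and $G_0\bmod p$ also has $e$ such factors. Let $q=p^\ell$, where $\ell$ is the largest multiple of $d!$ below $n^{1/4}$. The absolutely irreducible factors of $G_0\bmod p$ and of $G\bmod p$ are all defined over $\F_q$.

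Let $\nu$ be the number of zeros of $G$ in $\F_q^2$. All but $O(\sqrt q)$ elements $\alpha$ generate $\F_q$, and for these $\bA(\alpha)$ is equidistributed by Lemma \ref{equi}. So Lang--Weil gives $\E\nu=eq+O(\sqrt q)$. Evaluating at one such $\alpha$ also shows that $\disc_TG\not\equiv0\bmod p$ with probability $1-O(1/q)$. In that case, let $e'\ge e$ be the number of absolutely irreducible factors of $G$. Then $G\bmod p$ has at least $e'$ distinct ones, so $\nu\ge e'q-O(n^2\sqrt q)$. It follows that, with probability $1-O(n^2/\sqrt q)$, the factors of $G_0$ specialise to distinct absolutely irreducible polynomials. The Galois action on the factors is then unchanged.
\end{proof}

\subsection{Large prime factors at a fixed point}

Let $\tau=(1+\sqrt5)/2$, so that $0.48<\log\tau<0.49$. Let $q$ be a power of $3$ and $\rho=\tau^{1/q}$. The fundamental unit $\tau$ is not a cube in $\Q(\tau)$, so $\rho$ has degree $q$ over $\Q(\tau)$ and minimal polynomial $X^{2q}-X^q-1$ over $\Q$. It is a unit, with $q$ conjugates of modulus $\tau^{1/q}$ and $q$ of modulus $\tau^{-1/q}$. It is essential that the constant $\lambda$ below does not depend on $q$.

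\begin{lemma}\label{rough}
Put $\lambda=c^2/(600C)$. Let $H\in\Z[\rho][Y]$ have degree $d\ge1$ and leading coefficient $H_d$ of norm $\e^{O(n)}$. With probability $1-O_{q,d}(n^{-C})$, the number $a=A(\rho)$ satisfies $H(a)\ne0$ and
$$\sum_{\substack{\fp\nmid H_d\\ \log\Nm\fp>\lambda n/\log n}}v_\fp(H(a))\log\Nm\fp\ge\frac n5,$$
where $\fp$ runs over the primes of $\Q(\rho)$.
\end{lemma}
\begin{proof}
For $L<n$, let $J_L$ be the set of $1\le j\le L$ for which $\lfloor(j-1)/q\rfloor$ is even. A $J_L$-difference does not vanish at $\rho$, because $\rho,\dots,\rho^q$ are linearly independent over $\Q(\tau)$ and $\tau^2>2$. Its value has norm $O_q(\tau^L)$. By Lemma \ref{coins}, for $L$ large and every ideal $\fa$,
\begin{equation}\label{class}
\sup_b\Pro(a\equiv b\bmod\fa)\le\e^{-cL/3}\qquad\text{if }\Nm\fa\ge\e^L.
\end{equation}

We first bound the norm of $H(a)$ from below. For a conjugate $\rho'$ of $\rho$, take $J=\{n-1-2qi:0\le i<\sqrt n\}$ if $|\rho'|>1$, and $J=\{1+2qi:0\le i<\sqrt n\}$ otherwise. Since $\tau^2>5/2$, a $J$-difference has modulus at least $\frac13\min_{j\in J}|\rho'|^j$ at $\rho'$. So for any $\beta\in\C$, with overwhelming probability, $\log|A(\rho')-\beta|\ge n\log^+|\rho'|-O(\sqrt n)$. Applying this to the roots of the conjugates of $H$, we get
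\begin{equation}\label{size}
\log|\Nm(H(a)/H_d)|\ge dn\log\tau-O_{q,d}(\sqrt n).
\end{equation}
For each $\fp$, let $\beta_{\fp,1},\dots,\beta_{\fp,d}$ be the roots of $H$ in an algebraic closure of the completion at $\fp$, and put
$$w_\fp=\sum_i\max\big(0,v_\fp(a-\beta_{\fp,i})\big).$$
Then $w_\fp\ge v_\fp(H(a)/H_d)$, and $w_\fp=v_\fp(H(a))$ when $\fp\nmid H_d$. For an integer $e\ge1$, let $\mathcal E(\fp,e,i)$ be the event $v_\fp(a-\beta_{\fp,i})>e-1$. It confines $a$ to one class modulo $\fp^e$, and $w_\fp$ is at most the number of pairs $(e,i)$ for which it occurs.

Put $L=cn/(100C\log n)$ and $y=\e^{cL/6}=\e^{\lambda n/\log n}$. By \eqref{class}, the following two statements hold with overwhelming probability. First, $w_\fp=0$ for the $O(n)$ primes $\fp\mid H_d$ with $\Nm\fp>y$. Second, no $\mathcal E(\fp,e,i)$ occurs with $\Nm\fp\le y$ and $\Nm\fp^e>\e^L$; here it is enough to test the least such $e$ for each of $O_q(y)$ primes. When the second statement holds,
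$$\sum_{\Nm\fp\le y}w_\fp\log\Nm\fp\le\sum_{i=1}^dW_i,\qquad W_i=\sum_{\Nm\fp^e\le\e^L}\mathbf 1_{\mathcal E(\fp,e,i)}\log\Nm\fp.$$
By \eqref{size} and $\log\tau>2/5$, it remains to show that $\Pro(W_i\ge n/5)\ll n^{-C}$.

We average collision probabilities over the moduli, an idea also used in \cite{EV}. Let $\ell=\lfloor n/10\rfloor$ and $S=\sum_{1\le j\le\ell}a_j\rho^j$, and let $S'$ be an independent copy of $S$. The next $\ell$ terms of $a$ have the law of $\rho^\ell S$, so Cauchy--Schwarz gives
$$\sup_b\Pro(a\equiv b\bmod\fa)\le\Pro(\fa\mid S-S').$$
Let $m=\lceil C\log n\rceil$. We expand $W_i^m$ and apply this inequality to the least common multiple of the $m$ prime powers in each term:
$$\E W_i^m\le\E\Big(\sum_{\Nm\fp^e\le\e^L}\mathbf 1_{\fp^e\mid S-S'}\log\Nm\fp\Big)^m.$$
If $S\ne S'$, the inner sum is at most $\log|\Nm(S-S')|\le n/20$. It is always at most $\e^{2L}$, and $\Pro(S=S')\le\e^{-c\ell/2}$ by Lemma \ref{coins} with $J_\ell$. Hence
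$$\E W_i^m\le(n/20)^m+\e^{2Lm-c\ell/2}\le(n/20)^m+1,$$
and Markov's inequality gives $\Pro(W_i\ge n/5)\le2\cdot4^{-m}$.
\end{proof}

\subsection{A family of neighbouring polynomials}\label{family}

Choose integers $s$ and $w$ such that
\begin{equation}\label{parameters}
w=\big\lceil6(C+6+rds\kappa/\lambda)\big\rceil,\qquad \frac{s}{5\kappa}>2\log(2w)+1.
\end{equation}
This is possible because $w$ grows linearly with $s$. Let
$$R=\prod_{i=i_0}^{i_0+s-1}R_i,\qquad R_i=X^{2\cdot3^i}-X^{3^i}-1,$$
where $i_0$ is so large that $D_0(\rho,\bY')\ne0$ for every root $\rho$ of $R$. The polynomial $R$ is separable. By uniqueness of expansions in base $3$, we have $R=R^+-R^-$ with $R^\pm$ having coefficients in $\{0,1\}$.

Cut $[1,n^{1/4}]$ into blocks of length $n_0=\deg R+1$, discarding any remainder. Call a block \emph{active} if all its indices are free for $A_1$ and their coins spell $R^+$ or $R^-$. Let $I$ be the set of first indices of the active blocks. We condition on $A_2,\dots,A_k$, on $I$, and on the coefficients of $A_1$ outside the active blocks. Then $A_1$ equals
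$$P_\xi=P_0+\Delta R\sum_{j\in I}\xi_jX^j,$$
where $P_0$ is fixed and $\xi$ is uniform in $\{0,1\}^I$. We abbreviate $g_{P_\xi}$ and $f_{P_\xi}$ to $g_\xi$ and $f_\xi$. Their values above a root of $R$ do not depend on $\xi$.

Let $\rho_i$ be a root of $R_i$. Call a prime $\fp$ of $\Q(\rho_i)$ \emph{good} if $\fp\mid f_\xi(\rho_i)$, $\fp\nmid D(\rho_i)$ and $\log\Nm\fp>\lambda n/\log n$. Outside an event of probability $O(n^{-C})$, the data on which we have conditioned satisfy the following:
\begin{itemize}
\item $|I|\ge n^{1/5}$, $G$ is irreducible over $K$, and $D(\rho_i)\ne0$ for all $i$;
\item for each $i$, we have $f_\xi(\rho_i)\ne0$ and $\sum_{\fp\text{ good}}v_\fp(f_\xi(\rho_i))\log\Nm\fp\ge n/5$.
\end{itemize}
The first item follows from Chernoff's bound and Lemmas \ref{G-irred} and \ref{dobro}. The second is Lemma \ref{rough} for $H(Y)=\Res_T(G(\rho_i,T),U(\rho_i,T)-D(\rho_i)Y)$, whose leading coefficient is $\pm D(\rho_i)^d$. We assume both from now on. Since $\log|\Nm f_\xi(\rho_i)|\le\kappa n$, there are at most $s\kappa(\log n)/\lambda$ good primes in total.

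Fix embeddings of $\Qb$ in $\C$ and in each $\C_p$. Consider a triple $(p,\rho,\theta)$ such that $R(\rho)=G(\rho,\theta)=0$, the absolute value $|\cdot|_p$ induces a good prime of $\Q(\rho)\simeq\Q(\rho_i)$, and $|g_\xi(\rho,\theta)|_p<1$. We attach to it a \emph{disc} and a \emph{weight}:
$$\Di=\{(x,t)\in\cC:|x-\rho|_p<1,\ |t-\theta|_p<1\},\qquad\wt(\Di)=-\log|g_\xi(\rho,\theta)|_p.$$
As $f_\xi(\rho)=\prod_\theta g_\xi(\rho,\theta)$, summing over the roots $\rho$ which induce each good prime gives
\begin{equation}\label{total}
\sum_{\Di}\wt(\Di)=\sum_i\sum_{\fp\text{ good}}v_\fp(f_\xi(\rho_i))\log\Nm\fp\ge\frac{sn}5.
\end{equation}
We will repeatedly use that a non-zero element of $\Z[\rho]$ of norm $\exp(O(n^{1/3}))$ is a unit at every good prime. For instance $|R'(\rho)|_p=1$. Since also $|\disc_TG(\rho,T)|_p=1$, distinct discs with the same $p$ are disjoint.

\begin{lemma}\label{hensel}
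For all but $O(\log n)$ values of $\xi$, every disc $\Di$ contains exactly one zero $(x,t)$ of $g_\xi$. This zero is simple and large, and $|x-\rho|_p=\e^{-\wt(\Di)}$.
\end{lemma}
\begin{proof}
By Hensel's lemma, the points of $\Di$ have the form $(\rho+u,\eta(u))$ with $|u|_p<1$, where $\eta$ is a power series with $p$-integral coefficients and $\eta(0)=\theta$. Write $g_\xi(\rho+u,\eta(u))=\gamma_0+\gamma_1u+\cdots$. The coefficients are integral, and $|\gamma_0|_p=\e^{-\wt(\Di)}$.

The values of $\gamma_1$ for $\xi\ne\xi'$ differ by $\pm\Delta D(\rho)R'(\rho)\sum_{j\in I}(\xi_j-\xi'_j)\rho^j$. The sum is non-zero because $\rho^{n_0}$ has a conjugate greater than $2$, and its norm is $\exp(O(n^{1/4}))$. So the difference is a unit, and $|\gamma_1|_p=1$ for all $\xi$ but at most one. For these $\xi$ the series has exactly one zero with $|u|_p<1$. It is simple, and $|u|_p=|\gamma_0|_p$.

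The number $x=\rho+u$ is a root of $f_\xi$, and $|D(x)|_p=1$. Its minimal polynomial $P_x\in\Z[X]$ divides $f_\xi$, so $P_x(\rho)\ne0$, while $|P_x(\rho)|_p<1$. If $x$ were not large, $P_x(\rho)$ would have norm $\exp(O(n^{1/3}))$ and would be a unit. Finally, there are $O(\log n)$ discs.
\end{proof}

Discard the exceptional $\xi$. For a finite set $\cT\subset\cC$, define
$$\wt(\cT)=\int_{\Gal(\Qb/\Q)}\ \sum_{\Di\cap\sigma\cT\ne\emptyset}\wt(\Di)\,\mathrm d\sigma,$$
using the Haar probability measure. The function $g_\xi$ has at most $\kappa n$ zeros on $\cC$. By Lemma \ref{hensel}, the weights of the $\Gal(\Qb/K)$-orbits of its large zeros add up to \eqref{total}. So we can choose one such orbit $\cT_\xi$ with
\begin{equation}\label{heavy}
\wt(\cT_\xi)\ge\frac s{5\kappa}|\cT_\xi|.
\end{equation}
Call $\xi$ \emph{split} if $g_\xi$ has a second orbit of large zeros, and in that case choose one, $\cS_\xi$.

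The \emph{pattern} of $\xi$ consists of the integer $|\cT_\xi|$ and the set of pairs $(\sigma,\Di)$, with $\sigma\in\Gal(\Qb/\Q)/\Gal(\Qb/K)$, for which $\Di$ meets $\sigma\cT_\xi$. The part of this set belonging to $p$ is invariant under the decomposition group at $p$. That group permutes transitively the roots of $R_i$ inducing a given prime. So the set is determined by at most $rd$ bits for each good prime, and
\begin{equation}\label{patterns}
\#\{\text{patterns}\}\le n^{2+rds\kappa/\lambda}.
\end{equation}

\subsection{A Cauchy determinant}

The non-archimedean estimate in the next proof is the usual one for interpolation determinants \cite{BP,HB}.

\begin{prop}\label{det}
There do not exist $n^4$ distinct split elements $\xi$ with the same pattern and with mutual Hamming distances at most $2w$.
\end{prop}
\begin{proof}
Suppose they exist, and index them by $1\le i\le n^4$. For $i\ne j$,
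\begin{equation}\label{difference}
g_j-g_i=\Delta DRQ_{ij},\qquad 0\ne Q_{ij}\in\Z[X],\quad\deg Q_{ij}\le n^{1/4},\quad\|Q_{ij}\|_1\le2w.
\end{equation}
This function vanishes at no large point of $\cC$, so the sets $\cS_i,\cT_j$ are pairwise disjoint. Put
$$m=n^3,\qquad b=|\cT_1|,\qquad\cS=\bigcup_{i\le n^4}\cS_i,\qquad\cT=\bigcup_{j\le m}\cT_j.$$
Then $|\cS|\ge n^{13/3}/r$ and $|\cT|=mb\le\kappa n^4$. Every point $(x,t)$ of these sets has $h(x)=O(n^{-1/3}\log n)$, because $x$ is a large root of some $f_i$. Hence $h(t)=O(n)$.

\emph{The determinant.} Introduce the integer polynomials
$$G_1=\frac{G(x,t)-G(x',t)}{x-x'},\qquad G_2=\frac{G(x',t)-G(x',t')}{t-t'}.$$
For $z=(x,t)$ and $z'=(x',t')$ on $\cC$ we have $(x-x')G_1+(t-t')G_2=0$. For $z\ne z'$ we may therefore define
$$\Psi(z,z')=\frac{G_2}{x-x'}=-\frac{G_1}{t-t'},$$
using whichever expression has a non-zero denominator. As a function of $z$, it is regular on $\cC\setminus\{z'\}$. It has a simple pole at $z'$, where $G_2$ takes the value $\partial_TG(z')\ne0$. On the smooth projective model of $\cC$, all the points above $x'$ belong to $\cC$. So the first expression shows that the remaining poles are bounded by $d-1$ times the polar divisor of $t$, a divisor of degree $O(n)$ which does not depend on $z'$.

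The group $\Gal(\Qb/K)$ permutes the geometric components of $\cC$ transitively, and there are at most $d$ of them. Thus $\cS$ and $\cT$ are evenly spread among the components. A linear combination of the $\Psi(\cdot,z')$, $z'\in\cT$, which vanishes on $\cS$ has more zeros than poles on each component, so it is zero. Its coefficients then vanish, as the poles at the $z'$ show. Consequently there is a subset $\cS'\subset\cS$ of size $mb$ with
$$\Theta=\det\big(\Psi(z,z')\big)_{z\in\cS',\,z'\in\cT}\ne0.$$

\emph{A bound at every place.} For $v=(p,\sigma)$, with $p\le\infty$ and $\sigma\in\Gal(\Qb/\Q)$, put $|\beta|_v=|\sigma\beta|_p$. Write $\int\mathrm dv$ for summation over $p$ and integration over $\sigma$. For $\beta\ne0$ we have $\int\log|\beta|_v\,\mathrm dv=0$ and $\int\log^+|1/\beta|_v\,\mathrm dv=h(\beta)$. Let
$$\Lambda_v(z)=\big(\varpi_v\max(1,|x|_v,|t|_v)\big)^{E},\qquad\delta_v=\max(|x-x'|_v,|t-t'|_v),$$
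where $\varpi_v=2$ if $p=\infty$ and $\varpi_v=1$ otherwise. If $E$ is a large enough constant multiple of $n$, then bounding the divided differences of $G$ and $g_j$ gives
$$|\Psi(z,z')|_v\le\Lambda_v(z)\Lambda_v(z')/\delta_v,\qquad|g_j(z)-g_j(z')|_v\le\Lambda_v(z)\Lambda_v(z')\,\delta_v.$$
If $z\in\cS_i$ and $z'\in\cT_j$ with $j\ne i$, then $g_i(z)=g_j(z')=0$, so \eqref{difference} gives $g_j(z)-g_j(z')=\Delta D(x)R(x)Q_{ij}(x)$.

For $z\in\cS_i$, consider the following list of non-zero numbers $\beta$: the number $\Delta D(x)R(x)$; the $Q_{ij}(x)$ for $j\le m$, $j\ne i$; and, for each $z'\in\cT_i$, a non-zero number among $x-x'$ and $t-t'$. Let $\Pi_v(z)$ be the product of $\max(1,|1/\beta|_v)$ over this list. We have shown that
$$|\Psi(z,z')|_v\le\Pi_v(z)\Lambda_v(z)^2\Lambda_v(z')^2\qquad(z\in\cS,\ z'\in\cT).$$
Therefore
\begin{equation}\label{trivial}
|\Theta|_v\le\prod_{z\in\cS'}\Pi_v(z)\Lambda_v(z)^2\prod_{z'\in\cT}\Lambda_v(z')^2,
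\end{equation}
with an extra factor $(mb)!$ when $p=\infty$. Since $h(Q_{ij}(x))\le\log(2w)+n^{1/4}h(x)$, the height bounds give
\begin{equation}\label{loss}
\int\log\Lambda_v(z)\,\mathrm dv=O(n^2),\qquad\int\log\Pi_v(z)\,\mathrm dv\le m\big(\log(2w)+o(1)\big)+O(n^2).
\end{equation}

\emph{The gain at the discs.} Let $v=(p,\sigma)$, and let $\Di$ be a disc at $p$ such that $(\sigma,\Di)$ belongs to the common pattern. For every $i$, the only zero of $g_i$ in $\Di$ lies in $\sigma\cT_i$. So $\Di$ contains no point of $\sigma\cS$, and it contains $m$ points $(\rho+u_j,\eta(u_j))$ of $\sigma\cT$, with $|u_j|_p=\e^{-\wt(\Di)}$.

For $z\in\cS$, we have $|\sigma x-\rho|_p\ge1$ or $|\sigma t-\theta|_p\ge1$. The corresponding expression for $\Psi$ shows that $\Psi(\sigma z,(\rho+u,\eta(u)))$ is a power series in $u$ with coefficients of absolute value at most $\Lambda_v(z)$. Expand in this way the $m$ columns of $\sigma\Theta$ which belong to $\Di$. A term in which two of them receive the same exponent has two proportional columns, and vanishes. In the other terms the exponents add up to at least $\binom m2$. Distinct discs involve disjoint sets of columns, so we can do this for all of them at once. Hence \eqref{trivial} holds with the extra factor
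$$\exp\Big(-\binom m2\sum_{\Di\text{ at }p,\ \Di\cap\sigma\cT_1\ne\emptyset}\wt(\Di)\Big).$$

The product formula and \eqref{loss} now yield
$$0=\int\log|\Theta|_v\,\mathrm dv\le-\binom m2\wt(\cT_1)+mb\Big(m\big(\log(2w)+o(1)\big)+O(n^2)\Big).$$
As $m=n^3$, this says that $\wt(\cT_1)/b\le2\log(2w)+o(1)$, contradicting \eqref{heavy} and \eqref{parameters}.
\end{proof}

\subsection{Proof of Theorem \ref{transitive}}

Keep the conditioning of Section \ref{family}, and suppose that the split $\xi$ have density greater than $n^{-C}$ in $\{0,1\}^I$. Averaging over the centre, we find a Hamming sphere of radius $w$ which contains at least $n^{-C}\binom{|I|}w\ge n^{w/6-C}$ of them. By \eqref{parameters} and \eqref{patterns}, at least $n^4$ of these share a pattern. This contradicts Proposition \ref{det}.

So, with probability $1-O(n^{-C})$, the large zeros of $g_{A_1}$ on $\cC$ form exactly one orbit of $\Gal(\Qb/K)$. They are simple by Lemma \ref{hensel}. Apply Lemmas \ref{dobro} and \ref{avoid} to the closure of the image of $V\setminus V^0$ in $(k+1)$-space. Together with Lemma \ref{small}, they show that with overwhelming probability $Z$ lies in $V^0$ and is precisely this set of large zeros. The constants involved $K$ only through $r$. \qed

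\section{Ruling out subfields of intermediate degree}\label{subfields}

We now prove Proposition \ref{count}. Polynomials of bounded Mahler measure were counted by Dubickas and Konyagin \cite{DK}. Here we first record the approximate modulus of a polynomial on the unit circle, and then divide by an outer function, as in Szeg\H o's theorem.

Take $r_0=\max(8\kappa,c_1)$. We may fix the degree $N$ of $P$, its leading coefficient $\ell$, and the degree $r$ of the subfield $K$. Put $b=N/r\ge b_0$. By \eqref{silverman}, $\log|\disc K|=O(r\log n)$. By Couveignes' bound there are $\exp(O(r\log^4n))=\e^{o(n)}$ choices for $K$, and we fix one. In this section implied constants depend only on $\kappa$.

Write $P=\ell\prod_\sigma g_\sigma$, where $g\in K[X]$ is monic irreducible of degree $b$ and $g_\sigma$ is its image under $\sigma:K\to\C$. By Gauss's lemma, the fractional ideal $\fc$ generated by the coefficients of $g$ is the inverse of an integral ideal of norm $|\ell|$. There are at most $r^{\log_2|\ell|}=\e^{o(n)}$ such ideals, so we fix $\fc$ too. It remains to count the polynomials $g$.

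\subsection{Few profiles on the unit circle}

\begin{lemma}\label{profiles}
There is a set of $\e^{o(n)}$ tuples $(w_\sigma)_\sigma$ of positive step functions on the unit circle such that, for each $g$ as above, one of these tuples satisfies $|g_\sigma|\le w_\sigma$ for all $\sigma$, and
\begin{equation}\label{mean}
\log|\ell|+\sum_\sigma\frac1{2\pi}\int_0^{2\pi}\log w_\sigma\le\kappa\log n+O\big(r(\log n)^{3/4}\big).
\end{equation}
\end{lemma}
\begin{proof}
Put $L=\sqrt{\log n}$ and $\eps=L/b$. Let $\alpha_1,\dots,\alpha_b$ be the roots of $g_\sigma$. Let $\beta_i=\alpha_i$ if $|\alpha_i|\le1$, and $\beta_i=1/\overline{\alpha_i}$ otherwise. For $|u|\le1$ we have $|1-u|\le\e^{\eps/2}|1-\e^{-\eps}u|$. Hence
$$\log|g_\sigma(\e^{\mathrm i\theta})|\le v_\sigma(\theta):=\log M(g_\sigma)+\frac L2+\sum_i\log|1-\e^{-\eps-\mathrm i\theta}\beta_i|,$$
and $v_\sigma$ has mean $\log M(g_\sigma)+L/2$. With $s_j=\sum_i\beta_i^j$, Parseval's identity and $j\e^{-j\eps}\le1/\eps$ give
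$$\int_0^{2\pi}|v_\sigma'|^2=\pi\sum_{j\ge1}|s_j|^2\e^{-2j\eps}\le\frac{\pi E_\sigma}{\eps},\qquad
E_\sigma:=\sum_{j\ge1}\frac{|s_j|^2\e^{-j\eps}}j=-\sum_{i,i'}\log|1-\e^{-\eps}\beta_i\overline{\beta_{i'}}|.$$
Each diagonal term of $E_\sigma$ is at most $\log(2/\eps)$. For the others we use
$$|1-\beta_i\overline{\beta_{i'}}|\ge\frac{|\alpha_i-\alpha_{i'}|}{\max(1,|\alpha_i|)\max(1,|\alpha_{i'}|)},$$
and we obtain
$$E_\sigma\le b\log(2/\eps)+bL/2+(2b-2)\log M(g_\sigma)-\log|\disc g_\sigma|.$$
Now $\prod_\sigma M(g_\sigma)=M(P)/|\ell|$. Also $\disc g$ is a non-zero element of $\fc^{2b-2}$, so $\prod_\sigma|\disc g_\sigma|\ge|\ell|^{2-2b}$. It follows that $\sum_\sigma E_\sigma=O(N\log n)$, and by Cauchy--Schwarz
\begin{equation}\label{variation}
\sum_\sigma\int_0^{2\pi}|v'_\sigma|\ll(rN\log n/\eps)^{1/2}=N(\log n)^{1/4}.
\end{equation}

Cut the circle into $J=\lceil b/L\rceil$ equal arcs. On each arc, let $\log w_\sigma$ be the maximum of $v_\sigma$ rounded up to an integer. The mean of $\log w_\sigma$ exceeds that of $v_\sigma$ by at most $1+J^{-1}\int|v'_\sigma|$, so \eqref{mean} follows from \eqref{variation}.

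The values of the $\log w_\sigma$ on the first arc are integers of size $O(n\log n)$, which gives $\exp(O(r\log n))$ choices. Their successive differences are $\asymp N/L$ integers, whose absolute values add up to $O(N(\log n)^{1/4})$ by \eqref{variation}. This gives $\exp(O((N/L)\log\log n))$ choices. Both numbers are $\e^{o(n)}$.
\end{proof}

\subsection{Proof of Proposition \ref{count}}

Fix a tuple $(w_\sigma)$ satisfying \eqref{mean}. Let $W_\sigma$ be the outer function in the unit disc with boundary modulus $w_\sigma$. Thus $1/W_\sigma$ is bounded and analytic, and $\log W_\sigma(0)$ is the mean of $\log w_\sigma$. For $g=\sum_jc_jX^j$ with $|g_\sigma|\le w_\sigma$, let $z_j\in\C^r$ be the vector of the $j$-th Taylor coefficients of the functions $g_\sigma/W_\sigma$. By Parseval's identity, $\sum_j|z_j|^2\le r$.

The vector $z_j$ equals $(\sigma(c_j)/W_\sigma(0))_\sigma$ plus a vector determined by $c_0,\dots,c_{j-1}$. A non-zero $a\in\fc$ has $|\Nm a|\ge1/|\ell|$, so the inequality of arithmetic and geometric means and \eqref{mean} give
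$$\sum_\sigma\frac{|\sigma(a)|^2}{W_\sigma(0)^2}\ge\frac r{H^2},\qquad H=n^{\kappa/r}\exp\big(O((\log n)^{3/4})\big).$$
Thus, given $c_0,\dots,c_{j-1}$, distinct values of $c_j$ give vectors $z_j$ at distance at least $\delta=\sqrt r/H$.

Put $t_j=\lfloor2|z_j|/\delta\rfloor$, so that $\sum_jt_j\le\sum_j t_j^2\le4H^2$. There are at most $(b+2)^{4H^2}$ possible sequences $(t_j)_{0\le j\le b}$. Fix one. If $t_j=0$, there is at most one choice for $c_j$. If $t_j\ge1$, packing balls of radius $\delta/2$ shows that there are at most $(t_j+2)^{2r}\le3^{2rt_j}$ choices. So the number of $g$ is at most
$$\exp\big(O(H^2(r+\log n))\big).$$
When $8\kappa\le r\le\sqrt n$, the exponent is at most $n^{3/4+o(1)}$. When $\sqrt n<r\le\kappa n/b_0$, it is at most $(n/b_0)\exp(O((\log n)^{3/4}))=o(n)$. With Lemma \ref{profiles}, this proves the proposition. \qed

\section{Inertia and Frobenius at a small prime}\label{primes}

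We now prove Proposition \ref{local}. The plan of finding a prime with a single double root comes from \cite{BBK}. To exclude further multiple roots of large degree, we adapt Poonen's closed point sieve \cite{Po}, including his use of $p$-th powers to separate a function from its derivative.

All primes $p$ in this section are large enough that $p\nmid2\Delta$, and that $F\bmod p$ is absolutely irreducible and does not divide $B$. We call $\alpha\in\Fb_p^\times$ \emph{critical} if
$$f(\alpha)=0\qquad\text{and}\qquad f'(\alpha)\,B(\alpha,\bA(\alpha))=0.$$
With new variables $\mathbf Z=(Z_1,\dots,Z_k)$, put $H=\partial_XF+\sum_iZ_i\,\partial_{Y_i}F$. Then $f'=H(X,\bA,\bA')$, where $\bA'$ is the tuple of derivatives.

\subsection{Critical points of large degree}

Let $q=p^\ell$. The system $F=B=0$ has $O(q^{k-1})$ solutions in $\F_q^{k+1}$. Where $B\ne0$, the equation $H=0$ determines $Z_1$. Hence, uniformly in $p$ and $\ell$,
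\begin{equation}\label{jets}
\#\{(X,\bY,\mathbf Z)\in\F_q^{2k+1}:F=HB=0\}=O(q^{2k-1}).
\end{equation}

\begin{lemma}\label{tail}
For fixed $p$ and $m$, there is a critical point of degree greater than $m$ with probability at most $O(p^{-m})+o(1)$.
\end{lemma}
\begin{proof}
If $\alpha$ has degree $\ell\le n^{1/4}$, then Lemma \ref{equi}, applied to the square of its minimal polynomial, shows that $(\bA(\alpha),\bA'(\alpha))$ is equidistributed in $\F_{p^\ell}^{2k}$. By \eqref{jets}, the degrees in $(m,n^{1/4}]$ contribute $O(p^{-m})+o(1)$.

Now consider degrees greater than $n^{1/4}$. Lemma \ref{avoid} and \eqref{degree-bound} exclude the critical points at which $B$ vanishes. The others are roots of
$$f_*(X)=\Res_{Y_1}(F,H)(X,A_2,\dots,A_k,\bA')\in\F_p[X].$$
The resultant is non-zero because $F$ does not divide $H$. Evaluating at a point of degree $\lfloor n^{1/4}\rfloor$, we see that $f_*\ne0$ with probability $1-o(1)$. Condition on $A_2,\dots,A_k$ and on the coefficients of $A_1$ of index prime to $p$. This fixes $f_*$ and leaves $O(n)$ candidates $\alpha$. A candidate can be critical with $B\ne0$ only if $F(\alpha,Y_1,A_2(\alpha),\dots,A_k(\alpha))$ is a non-zero polynomial, so only for $O(1)$ values of $A_1(\alpha)$. Since $\alpha^p$ has the same degree as $\alpha$, Lemma \ref{coins} with $J=\{p,2p,\dots,\lfloor n^{1/4}\rfloor p\}$ shows that each value has conditional probability $O(\e^{-cn^{1/4}})$.
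\end{proof}

\subsection{Proof of Proposition \ref{local}}

Fix $\eta>0$. We show that the conclusion fails with probability at most $3\eta+o(1)$.

\emph{Extreme coefficients.} Couple the $A_i$ so that they agree modulo $X^n$ with independent random power series $\widetilde A_i$. These have no atoms, so $F(X,\widetilde A_1,\dots,\widetilde A_k)\ne0$ almost surely. Hence the order of $f$ at $0$ and its lowest non-zero coefficient are tight as $n\to\infty$. Let $\delta\ge1$ be the total degree of $F$ in $\bY$. The same argument in $\Q((1/X))$, applied to $X^{-n}\bA$ and to the homogeneous part of $F$ of degree $\delta$, shows that $\deg f-\delta n$ and the leading coefficient of $f$ are tight. So we can fix a large $y_0$ such that, with probability at least $1-\eta$, we have $\deg f_1\ge n/2$ and no prime $p>y_0$ divides an extreme coefficient of $f_1$.

\emph{A single double root.} Call a critical point \emph{ordinary} if it is the class of an integer $\alpha$ with
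$$p\nmid B(\alpha,\bA(\alpha))f''(\alpha),\qquad p^2\nmid f(\alpha).$$
This does not depend on the lift, since then $p\mid f'(\alpha)$. Fix $y$ with $\prod_{y_0<p\le y}(1-1/2p)<\eta$. By Lemma \ref{tail}, we can fix $m$ such that, with probability at least $1-\eta-o(1)$, no $p\in(y_0,y]$ has a critical point of degree greater than $m$. Let $\mathcal E_p$ be the event that there is exactly one critical point of degree at most $m$, and that it is ordinary.

These events depend only on the image of $\bA$ in the finite ring
$$\Z[X]\big/\big(\textstyle\prod_pp^2,\ (X^{u}-1)^3\big),\qquad u=\prod_p(p^{m!}-1),$$
the products being over $y_0<p\le y$. By Lemma \ref{equi}, up to an error $o(1)$ we may take this image to be uniform. The conditions at distinct maximal ideals then become independent.

In this model, by \eqref{jets}, the expected number of critical points at $p$ of degree at most $m$ is $O(1/p)$, uniformly in $m$. By Lang--Weil, the expected number of $\alpha\in\F_p^\times$ with $f(\alpha)=0\ne B(\alpha,\bA(\alpha))$ is $1+O(p^{-1/2})$. At such a point $\partial_{Y_1}F\ne0$. Varying $A_1'(\alpha)$, $A_1''(\alpha)$ and the second $p$-adic digit of $A_1(\alpha)$, we find that it is an ordinary critical point with conditional probability $p^{-1}(1-1/p)^2$. Therefore
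$$\Pro(\mathcal E_p)=\frac{1+O(p^{-1/2})}p\ge\frac1{2p},$$
provided $y_0$ was chosen large enough. So some $\mathcal E_p$ occurs with probability at least $1-\eta-o(1)$. For this $p$, the only critical point is ordinary, and (i) and (ii) follow from Hensel's lemma.

\emph{A factor of prime degree.} It remains to prove that (iii) has probability $1-o(1)$ for each of the finitely many $p\in(y_0,y]$. Let $\nu_j$ be the number of distinct monic irreducible divisors of $f\bmod p$ of degree $j$. Lemma \ref{equi} and Lang--Weil give
$$\E\nu_j=\frac{1+O(p^{-j/2})}j\qquad(2\le j\le n^{1/4}).$$
Moreover, divisibility by two distinct irreducibles in this range is independent up to an error $O(\exp(-n^{2/3}))$. So the sum of $\nu_\ell$ over the primes $\ell\in(b_0,n^{1/5}]$ has mean $\frac1{10}\log\log n+O(1)$ and variance $O(\log\log n)$. It is therefore positive with probability $1-o(1)$. On the other hand, the expected number of pairs of distinct factors of degrees $\ell$ and $j\ell$, with $\ell$ in this range and $j\le b_0$, is
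$$\ll\sum_{\ell>b_0}\ \sum_{j\le b_0}\frac1{j\ell^2}+o(1)=o(1).$$
This proves (iii). \qed

\section{Proofs of the main results}\label{final}

\subsection{The wreath product}

\begin{proof}[Proof of Theorem \ref{master}]
Number the variables as in Section \ref{curve}, so that $\partial_{Y_1}F\ne0$. Since $V$ is geometrically integral, $F$ is absolutely irreducible. By spreading out, we can choose $B$ as in Proposition \ref{local} such that the open subset $\{B\ne0\}$ of $V$ is the generic fibre of a finite \'etale $\Gamma$-torsor over $\operatorname{Spec}\Z[X,\bY][1/B]/(F)$. All the assertions below hold with probability $1-o(1)$.

By Lemma \ref{small}, $f$ vanishes at no root of unity. By Lemmas \ref{dobro} and \ref{avoid}, $B(\alpha,\bA(\alpha))\ne0$ at every non-zero root $\alpha$ of $f$. So $Z$ is a $\Gamma$-torsor over the set of roots of $f_1$. Let $\mathcal G\subset\Gamma\wr\Sym_N$ be the image of $\Gal(\Qb/\Q)$. Theorem \ref{transitive}, applied to $V$ and to the hypersurface $F=0$, shows that $\mathcal G$ is transitive on $Z$ and that $f_1$ is irreducible. By Proposition \ref{local}, $N=\deg f_1\ge n/2$. Fix $z=(x,t)\in Z$ and a prime $p$ as in that proposition.

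\emph{Subfields of bounded degree.} Let $r_0$ be given by Proposition \ref{count}, for a $\kappa$ such that $\deg f\le\kappa n$ and $M(f)\le n^\kappa$. Put $r=\max(r_0,|\Gamma|)$. We have $h(x)=O((\log n)/n)$, hence $h(t)=O(\log n)$. Applying \eqref{silverman} twice gives $\rd\Q(z)=n^{O(1)}$. By Schmidt's bound, the subfields of $\Q(z)$ of degree at most $r$ belong to a deterministic list of $n^{O(1)}$ fields. By Theorem \ref{transitive} with $C$ large, $Z$ is a single orbit over every field $K$ in the list. If $K\subset\Q(z)$, this forces $[\Q(z):K]=[\Q(z):\Q]$. Thus
\begin{equation}\label{no-subfield}
\Q(z)\text{ has no subfield of degree between }2\text{ and }r.
\end{equation}

\emph{Primitivity.} By \eqref{SZ} and \eqref{degree-bound}, a given irreducible polynomial of degree at least $n/2$ divides $f$ with probability $O(\e^{-cn/2})$. So Proposition \ref{count} excludes the subfields of $\Q(x)$ of degree between $r_0$ and $N/b_0$.

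Suppose now that the roots of $f_1$ have a system of blocks of size $b$, with $2\le b\le b_0$. By (ii) and (iii), a Frobenius element at $p$ has a cycle of prime length $\ell>b_0$. This cycle does not fit in one block, so it visits $\ell$ blocks. Their other $(b-1)\ell$ points form cycles with lengths in $\{\ell,\dots,(b-1)\ell\}$, contrary to (iii). Hence $\mathcal G$ acts primitively on the roots of $f_1$.

\emph{Reflections.} Call \emph{reflection} an involution in $\Gamma\wr\Sym_N$ which exchanges two fibres and fixes the other fibres pointwise. By (ii), some element $\iota$ of the inertia group at $p$ acts on the roots of $f_1$ as a transposition. By (i), the fibre above any root $\alpha$ is unramified over $\Q_p(\alpha)$. So an element of inertia which fixes $\alpha$ fixes its fibre pointwise. Applying this to $\iota$ and $\iota^2$, we see that $\iota$ is a reflection. A primitive group containing a transposition is the symmetric group, so $\mathcal G$ maps onto $\Sym_N$. By conjugation, any two fibres are exchanged by a reflection of $\mathcal G$.

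The reflections of $\mathcal G$ generate a normal subgroup, each of whose orbits meets every fibre. These orbits form a system of at most $|\Gamma|$ blocks for $\mathcal G$, and by \eqref{no-subfield} there is only one. Join two distinct points of $Z$ when a reflection of $\mathcal G$ exchanges them. The resulting graph is connected, and each point has a neighbour in every other fibre. If $z_0,z_1,z_2$ is a path through three distinct fibres, conjugating one reflection by the other shows that $z_0$ and $z_2$ are joined.

Suppose that $z_0,z_1,z_2,z_3$ is a shortest path. By the last remark it alternates between two fibres. A neighbour of $z_0$ in a third fibre is then joined successively to $z_1$, $z_2$ and $z_3$, which gives a shorter path. So all distances are at most $2$, and any two points in distinct fibres are joined. Since a reflection is determined by one pair of points that it exchanges, $\mathcal G$ contains all reflections.

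In particular $\mathcal G$ contains $\Sym_N$ and the elements $(\gamma,\gamma^{-1},1,\dots,1)$. The commutator of $(\gamma,\gamma^{-1},1,\dots)$ and $(\gamma',1,\gamma'^{-1},\dots)$ is $([\gamma,\gamma'],1,1,\dots)$. These elements and $\Sym_N$ generate $(\Gamma\wr\Sym_N)^0$.
\end{proof}

\subsection{The case of a hypersurface}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V$ be the hypersurface $F=0$, with its coordinate functions. The first assertion is Theorem \ref{master} with $\Gamma$ trivial, together with the reducedness in Theorem \ref{transitive}.

For \eqref{rate}, assume only that $F$ is irreducible over $\Q$. Theorem \ref{transitive} with $K=\Q$ shows that, with probability $1-O(n^{-C})$, the non-special roots of $f$ are simple and form exactly one Galois orbit. On this event, $f$ is reducible if and only if it has a special root. By Lemma \ref{small}, a special root outside $U_C$ occurs with probability $O(n^{-C/2})$.
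\end{proof}

\end{document}
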